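\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\HT}{\overline{\Delta}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
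\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Higher $F$-rationality at a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if one fibre of a flat family in mixed characteristic is $m$-$F$-rational, then the nearby generic fibre is $m$-rational. The prime and the ramification of the base are arbitrary. We also show that a normal variety in characteristic zero is pre-$m$-rational if and only if its reductions modulo large primes are pre-$m$-$F$-rational, with no assumption on the singular locus.
\end{abstract}

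\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Many classes of singularities in characteristic zero can be recognised from the action of Frobenius on their reductions. The model case is the theorem of Smith, Hara, and Mehta--Srinivas \cite{Smi97,Har98,MS97}, by which a singularity is rational exactly when it is $F$-rational modulo all large primes. How large the prime must be depends on a resolution of singularities, which makes the theorem hard to use as a test. Ma and Schwede \cite{MS21} removed this difficulty by showing that one $F$-rational reduction, at any prime, forces rationality.

Higher rational singularities \cite{FL24,SVV} refine rationality by taking differential forms into account. Kawakami and Witaszek found their counterpart in positive characteristic. We recall it in one of their equivalent forms; the notation is explained in Subsection \ref{ss:Cartier}.

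\begin{definition}[{\cite[Definition 3.1 and Theorem A]{KW26}}]\label{def:main}
A normal $d$-dimensional variety $X$ over a perfect field of characteristic $p>0$ is \emph{pre-$m$-$F$-rational} if
\begin{enumerate}
\item $X$ is $F$-rational,
\item $C\colon Z\Omega^{[i]}_X\to\Omega^{[i]}_X$ is surjective for $i\le m$, and
\item $C_n\colon H^j_x(Z_n\Omega^{[i]}_X)\to H^j_x(\Omega^{[i]}_X)$ is zero for every closed point $x$ when $0<i\le m$, $i+j\le d$, and $n\gg0$.
\end{enumerate}
It is \emph{$m$-$F$-rational} if in addition $\codim_X\Sing(X)>2m+1$.
\end{definition}

The main theorem of \cite{KW26} says that an $m$-rational variety has $m$-$F$-rational reductions over a dense open subset of the base of a model. Conversely, a Zariski-dense set of $m$-$F$-rational reductions forces $m$-rationality. Our main result replaces the dense set by a single, arbitrary point.

\begin{theoremA}\label{thm:A}
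Let $A$ be a Noetherian domain whose fraction field $K$ has characteristic zero, and let $\cX$ be a flat separated $A$-scheme of finite type. Let $s\in\Spec A$ be a point whose residue field is perfect of characteristic $p>0$. If the fibre $X_s$ is $m$-$F$-rational, then $X_s$ has an open neighbourhood in $\cX$ whose generic fibre is $m$-rational. In particular, if $\cX$ is proper over $A$, then $X_K$ is $m$-rational.
\end{theoremA}

There is no restriction on $p$ in terms of $m$ or the dimension, and none on the ramification of $A$. The singularities need not be isolated, Gorenstein, or complete intersections. The case $m=0$ is the theorem of Ma and Schwede. Together with \cite[Theorem C]{KW26}, we obtain for every integral proper flat $\bZ$-scheme $\cX$ and every prime $p$ that
\begin{align*}
\cX_{\mathbb F_p}\text{ is $m$-$F$-rational}\ &\Longrightarrow\ \cX_\bQ\text{ is $m$-rational}\\
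&\Longleftrightarrow\ \cX_{\mathbb F_\ell}\text{ is $m$-$F$-rational for all $\ell\gg0$.}
\end{align*}

Our argument needs less than the codimension bound in Definition \ref{def:main}. For instance, it applies to isolated singularities for every $m$.

\begin{theoremA}\label{thm:B}
With $A$, $\cX$, and $s$ as in Theorem \ref{thm:A}, suppose that $X_s$ is pre-$m$-$F$-rational of pure dimension $d$ and that
\[
\codim_{X_s}\Sing(X_s)\ge\min\{m+2,d\}.
\]
Then $X_s$ has an open neighbourhood in $\cX$ whose generic fibre is pre-$m$-rational.
\end{theoremA}

Some assumption on the singular locus is necessary here. For every $p$ and every $m\ge1$ the conclusion can fail when the codimension is two (Example \ref{ex:sharp}), so the bound is sharp for $m=1$. For $m\ge2$ we do not know whether $m+2$ can be lowered to $3$.

For large primes the singular locus plays no role. The following was proved in \cite[Theorems 4.2 and 4.7]{KW26} under the assumption $m<\codim_X\Sing(X)$.

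\begin{theoremA}\label{thm:C}
Let $X$ be a normal variety over a field $K$ of characteristic zero, with a model over a finitely generated $\bZ$-subalgebra $A\subseteq K$. For every $m\ge0$ the following are equivalent:
\begin{enumerate}
\item $X$ is pre-$m$-rational,
\item $X_s$ is pre-$m$-$F$-rational for all closed points $s$ of a dense open subset of $\Spec A$,
\item $X_s$ is pre-$m$-$F$-rational for a Zariski-dense set of closed points $s\in\Spec A$.
\end{enumerate}
\end{theoremA}

Let us describe the proof of Theorem \ref{thm:A}. At a given prime a resolution need not have good reduction, so the method of \cite{KW26} is unavailable. Following the strategy of \cite{MS21}, we replace the resolution by a big Cohen--Macaulay algebra, namely the completed absolute integral closure $\widehat{R^+}$ studied by Bhatt \cite{Bha20}. Pulling forms back to finite covers does not help, because inseparable covers kill them. Instead, we view the sheaves $\Omega^i$ as the cohomology sheaves of the Hodge--Tate complex of \cite{BS22}, which maps to $\widehat{R^+}$. As in \cite{Bha20}, prismatic cohomology supplies a Frobenius. We show that divided Frobenii can be applied indefinitely to a local cohomology class that dies in $\widehat{R^+}$. The reduction of such a class then lies in the image of every $C_n$, and so it vanishes by Definition \ref{def:main}(3).

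\section{Preliminaries}

\subsection{Notation and terminology}\label{ss:notation}
\begin{itemize}
\item A \emph{variety} is an integral separated scheme of finite type over a field. For normal schemes, properties of singularities are imposed on each connected component.
\item For a complex $\cF$ and a scalar $a$, we write $\cF/a$ for the cone of multiplication by $a$, and $\widehat\cF$ for the derived $p$-completion.
\item For a point $z$ of a Noetherian scheme $X$ and a complex $\cF$ of abelian sheaves, $H^j_z(\cF)$ is the cohomology of the inverse image of $\cF$ on $\Spec\cO_{X,z}$ with support in the closed point.
\item On a $d$-dimensional variety we put $\bD=R\mathcal{H}om(-,\omega_X^\bullet)[-d]$. If $z$ has codimension $h$ and $\cF\in D^b_{\rm coh}(X)$, then $H^{h-i}_z(\cF)$ is Matlis dual to the completed stalk of $\cH^i(\bD\cF)$. Hence the vanishing of these groups, and the vanishing or injectivity of maps between them, are open conditions on $z$. They can be tested at closed points and are insensitive to extending the ground field.
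\end{itemize}

\subsection{Higher rational singularities}
Let $X$ be a normal $d$-dimensional variety in characteristic zero, and let $\DB^i_X$ be the graded pieces of its Du Bois complex. Following \cite{SVV}, $X$ is \emph{pre-$m$-rational} if $\bD\DB^{d-i}_X$ has no cohomology in positive degrees for $i\le m$. It is \emph{$m$-rational} if moreover $\codim_X\Sing(X)>2m+1$. Both notions reduce to rationality for $m=0$, and both are insensitive to extending the ground field.

\begin{theorem}\label{thm:char0}
Let $\pi\colon Y\to X$ be a projective log resolution with reduced exceptional divisor $E$.
\begin{enumerate}
\item If $X$ has rational singularities, then $\cH^0(\DB^i_X)=\pi_*\Omega^i_Y=\Omega^{[i]}_X$ for all $i$.
\item If $X$ is pre-$m$-rational, then the natural maps $\Omega^{[i]}_X\to\DB^i_X\to\bD\DB^{d-i}_X$ are isomorphisms for $i\le m$.
\item Let $P^i$ denote either $R\pi_*\Omega^i_Y$ or $R\pi_*\Omega^i_Y(\log E)$. Then $X$ is pre-$m$-rational if and only if
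\[
H^j_x(\cH^0(\DB^i_X))\to H^j_x(P^i)
\]
is injective for all closed points $x$, all $i\le m$, and all $j\le d-i$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1) see \cite[Corollaries 1.8 and 1.12]{KS21}, and for (2) see \cite[Theorem B, Lemma 2.4, Remark 2.5]{SVV}. Statement (3) is proved in \cite[Corollary 4.10 and \S1.1]{KW25} both for $R\pi_*\Omega^i_Y(\log E)$ and for the intersection Du Bois complex $I\DB^i_X$. By the decomposition theorem there is a factorisation
\[
\DB^i_X\to I\DB^i_X\to R\pi_*\Omega^i_Y\to R\pi_*\Omega^i_Y(\log E),
\]
so the criterion holds for $R\pi_*\Omega^i_Y$ as well.
\end{proof}

\begin{remark}\label{rem:top}
Suppose that $d\ge2$. Reflexive sheaves have $H^0_x=H^1_x=0$ at closed points. By (1) and (3), a pre-$(d-2)$-rational variety is therefore pre-$m$-rational for every $m$.
\end{remark}

\subsection{Cartier operators}\label{ss:Cartier}
On a smooth scheme over a perfect field of characteristic $p$, let $B^i\subseteq Z^i\subseteq F_*\Omega^i$ be the exact and the closed forms, and let $C\colon Z^i\to\Omega^i$ be the Cartier operator. Put $Z^i_1=Z^i$ and $Z^i_{n+1}=\{\omega\in Z^i: C\omega\in Z^i_n\}$. The $n$-fold iterate $C_n$ is defined on $Z^i_n\subseteq F^n_*\Omega^i$, and its kernel is denoted by $B^i_n$. These sheaves are locally free and contravariantly functorial, and there are exact sequences
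\begin{gather}
0\to B^i_n\to Z^i_n\xrightarrow{C_n}\Omega^i\to0,\label{eq:BZO}\\
0\to Z^i\to F_*\Omega^i\xrightarrow{d}B^{i+1}\to0,\label{eq:ZOB}\\
0\to F_*B^i_{n-1}\to B^i_n\xrightarrow{C_{n-1}}B^i\to0.\label{eq:BBB}
\end{gather}
On a normal variety $X$, the direct images of $\Omega^i$, $Z^i_n$, $B^i_n$ from the smooth locus are denoted by $\Omega^{[i]}_X$, $Z_n\Omega^{[i]}_X$, $B_n\Omega^{[i]}_X$. Pre-$m$-$F$-rationality is preserved by extensions of perfect fields. This follows from Subsection \ref{ss:notation} and, for $F$-rationality itself, from \cite[Theorem 3.1]{Vel95}.

\begin{proposition}\label{prop:charp}
Let $X=\Spec R$ be pre-$m$-$F$-rational with $\codim_X\Sing(X)\ge m+2$, and let $z\in X$ be a point of codimension $h$. Then:
\begin{enumerate}
\item $H^j_z(\Omega^{[i]}_X)=0$ when $i\le m$ and $i+j<h$,
\item $C_n\colon H^{h-i}_z(Z_n\Omega^{[i]}_X)\to H^{h-i}_z(\Omega^{[i]}_X)$ is zero when $0<i\le m$ and $n\gg0$,
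\item $H^h_z(R)\to H^h_z(R^+)$ is injective, where $R^+$ is an absolute integral closure.
\end{enumerate}
\end{proposition}
\begin{proof}
At closed points (1) is \cite[Theorem 3.4]{KW26} and (2) is part of the definition. Both pass to $z$ by Subsection \ref{ss:notation}. Statement (3) is well known. If a class $\xi$ dies in a finite extension $R\subseteq R'$, choose an $R$-linear map $R'\to R$ sending $1$ to some $g\ne0$. Then $gF^n(\xi)=0$ for all $n$, so $\xi=0$ because $R_z$ is $F$-rational.
\end{proof}

\subsection{Prismatic cohomology}\label{ss:prism}
Let $V$ be a complete discrete valuation ring of mixed characteristic with uniformiser $\varpi$ and algebraically closed residue field $k$. Put $W=W(k)$ and $\fS=W[[u]]$, with Frobenius lift $\varphi(u)=u^p$. Let $e\in\fS$ be the Eisenstein polynomial of $\varpi$, so that $\fS/e=V$. We trivialise Breuil--Kisin twists by means of $e$.

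Let $\fU$ be a smooth $p$-adic formal $V$-scheme with special fibre $U$. Its prismatic complex $\Delta=\Delta_{\fU/\fS}$ is a commutative algebra in the derived category of Zariski sheaves of $\fS$-modules on $U$, and it carries a $\varphi$-semilinear Frobenius. Put
\[
\HT=\Delta/e,\qquad \Delta^{(1)}=\Delta\otimes_{\fS,\varphi}\fS,\qquad G^b=\tau^{\le b}\HT.
\]
We use the following results of Bhatt and Scholze, all functorial in $\fU$.
\begin{itemize}
\item[(P1)] The cohomology sheaves of $\HT$ with the Bockstein differential form the de Rham algebra $\Omega^\bullet_\fU$ of $\fU$ over $V$ \cite[Theorem 4.11]{BS22}.
\item[(P2)] The linearised Frobenius factors as $\Delta^{(1)}\cong L\eta_e\Delta\to\Delta$. Reduction modulo $e$ and (P1) give an isomorphism of commutative algebras $\Delta^{(1)}/e\cong\Omega^\bullet_\fU$ \cite[Theorem 15.3 and Corollary 15.4]{BS22}.
\item[(P3)] There is an isomorphism $G^1\cong\widehat L_{\fU/\fS}[-1]$ compatible with the maps to $\Omega^1_\fU[-1]$ (\cite[\S4]{BS22}, \cite[Proposition 3.2.1]{ALB23}).
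\end{itemize}
We write $\iota\colon G^b\to\HT$ and $\pr\colon G^b\to\Omega^b_\fU[-b]$ for the natural maps, and use the same letters for their reductions. By (P2) we have isomorphisms
\begin{equation}\label{eq:kappa}
\Delta\otimes^L_\fS k\cong\Delta^{(1)}\otimes^L_\fS k\cong\Omega^\bullet_U,
\end{equation}
the first of which is semilinear for the Frobenius of $k$. We treat them as identifications. The cohomology sheaves of $\HT$ are flat over $V$, so $G^b/\varpi=\tau^{\le b}\Omega^\bullet_U$. The next lemma records standard properties of the Nygaard filtration.

\begin{lemma}\label{lem:Nygaard}
There are $\fS$-linear maps $\cdots\to\cN^1\to\cN^0=\Delta^{(1)}$ and
\[
\varphi_b\colon\cN^b\to\Delta,\qquad q_b\colon\cN^b\to G^b,\qquad \gamma_b\colon\cN^b\to\Omega^{\ge b}_U
\]
with the following properties.
\begin{enumerate}
\item $\cN^{b+1}\to\cN^b\xrightarrow{q_b}G^b$ is an exact triangle, and $\varphi_b \bmod e$ equals $\iota\circ q_b$.
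\item $\varphi_0$ is the linearised Frobenius, and its restriction to $\cN^b$ is $e^b\varphi_b$.
\item $\gamma_0$ is the reduction map given by \eqref{eq:kappa}, and $\gamma_b$ lifts its restriction to $\cN^b$. The reduction of $\pr\circ\, q_b$ modulo $\varpi$ is $\gamma_b$ followed by $\Omega^{\ge b}_U\to\Omega^b_U[-b]$.
\item There is $\lambda\in k^\times$ such that $C=\lambda^b\pr$ as maps $\tau^{\le b}\Omega^\bullet_U\to\Omega^b_U[-b]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Represent $\Delta$ by a complex $K^\bullet$ of $e$-torsion-free sheaves in non-negative degrees. By (P2), $\Delta^{(1)}$ is represented by the subcomplex $\eta_eK^\bullet$ with terms $\{v\in e^iK^i: dv\in e^{i+1}K^{i+1}\}$. Put $\cN^b=\eta_eK^\bullet\cap e^bK^\bullet$, and let $\varphi_b$ be division by $e^b$. This division identifies $\cN^b/\cN^{b+1}$ with $\tau^{\le b}(K^\bullet/e)$, which defines $q_b$. Let $\gamma_b$ send $v$ in degree $i$ to the class of $v/e^i$ in $\cH^i(K^\bullet/e)/\varpi=\Omega^i_U$; this class is zero for $i<b$. Then (1)--(3) hold by construction.

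For (4), note that $C$ and $\pr$ both induce isomorphisms $\cH^b(\Omega^\bullet_U)\to\Omega^b_U$. They differ by a graded $k$-algebra automorphism $\theta$ of $\bigoplus_b\Omega^b_U$ that is functorial in $\fU$. Take for $\fU$ the affine line with coordinate $t$. Functoriality for $V$-points gives $\theta(t)=t$, and functoriality for translations gives $\theta(dt)=\lambda\,dt$ for a constant $\lambda\ne0$. Every function on an arbitrary $U$ is locally a pullback of $t$, so $\theta=\lambda^b$ in degree $b$.
\end{proof}

The Hodge--Tate complex splits up to non-zero constants. The construction in higher degrees is the antisymmetrisation of Deligne--Illusie \cite{DI87}.

\begin{lemma}\label{lem:split}
There are maps $\alpha_i\colon\Omega^i_\fU[-i]\to G^i$, functorial in $\fU$, such that $\pr\circ\,\alpha_i$ is multiplication by a non-zero element $a_i\in V$.
\end{lemma}
\begin{proof}
Put $a=e'(\varpi)\ne0$, so that $L_{V/W}\cong V/a$, and fix a null-homotopy of multiplication by $a$ on this complex. For a smooth $V$-algebra $S$, the triangle
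\[
L_{S/W}\to L_{S/V}\to S\otimes^L_VL_{V/W}[1]
\]
then gives a functorial $S$-linear map $L_{S/V}\to L_{S/W}$ lifting multiplication by $a$. Compose it with $L_{S/W}\to L_{S/\fS}$ and complete. By (P3) this yields $\alpha_1$. Let $\alpha_0$ be the unit map, and for $i\ge 2$ let $\alpha_i$ be the composition
\[
\Omega^i_\fU[-i]\to(\Omega^1_\fU[-1])^{\otimes i}\xrightarrow{\alpha_1^{\otimes i}}(G^1)^{\otimes i}\to G^i,
\]
where the first map is the signed sum over all permutations and the last is multiplication. Then $a_i=\pm\, i!\,a^i$.
\end{proof}

By left Kan extension from polynomial algebras \cite[Construction 7.6]{BS22}, the complex $\HT_S$ is defined for every $V$-algebra $S$. The maps $\iota\circ\alpha_i$ extend to functorial maps $\widehat{L\Omega^i_{S/V}}[-i]\to\HT_S$, where $L\Omega^i_{S/V}$ is the $i$-th derived exterior power of the cotangent complex.

\subsection{Absolute integral closures}\label{ss:plus}
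Let $X=\Spec R$ be an integral flat $V$-scheme of finite type with non-empty special fibre $X_0$. Let $\cB$ be the $p$-adic completion of the quasi-coherent sheaf associated with $R^+$, regarded as a sheaf on $X_0$.

\begin{theorem}[{Bhatt, \cite[Theorems 1.1 and 1.11]{Bha20}}]\label{thm:Bhatt}\leavevmode
\begin{enumerate}
\item If $z\in X_0$ has codimension $h$, then $H^j_z(R^+/p)=0$ for $j<h$.
\item Let $\pi\colon Y\to X$ be proper and birational with $Y$ integral, and let $Y^+$ be its absolute integral closure. Then $R\Gamma(Y^+,\cO/p)=R^+/p$. Consequently, $R\pi_*\widehat\cO_{Y^+}=\cB$.
\end{enumerate}
\end{theorem}

For an affine open subset $\Spec S$ of $X$ or $Y$, the ring $\widehat{S^+}$ is perfectoid. Fix a compatible system $\varpi^\flat$ of $p$-power roots of $\varpi$ in $R^+$. The assignment $u\mapsto[\varpi^\flat]$ makes $A_{\rm inf}(\widehat{S^+})$ an object of the prismatic site of $\widehat S$ over $\fS$, and hence gives a functorial map $\HT_S\to\widehat{S^+}$.

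The rings $A_{\rm inf}(\widehat{S^+})$ define a sheaf $\bA$ on $X_0$ with bijective Frobenius and with $\bA/e=\cB$. If $\fU$ is the smooth locus of the formal completion of $X$, we obtain an $\fS$-linear, Frobenius-equivariant map
\[
\rho\colon\Delta\to\bA|_U.
\]
Modulo $e$, its restriction to $G^0=\cO_\fU$ is the natural map to $\cB|_U$.

\section{An injectivity theorem in mixed characteristic}

\begin{setting}\label{setting}
Let $V$ be as in Subsection \ref{ss:prism}, with fraction field $K$. Let $X=\Spec R$ be a normal integral flat $V$-scheme of finite type. Assume that $X_0$ is a pre-$m$-$F$-rational variety of dimension $d$ whose singular locus has codimension at least $m+2$. Let $\nu\colon U\to X_0$ be the inclusion of the smooth locus, and let $\fU$ be the corresponding smooth formal scheme.
\end{setting}

\subsection{Local cohomology of the Hodge--Tate complex}
Prismatic cohomology is well behaved only on $U$, so we extend it by zero. Fix a point $z\in X_0$ of codimension $h$. For a complex $\cF$ of abelian sheaves on $U$, put
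\[
\sH^a(\cF)=H^a_z(\nu_!\cF),\qquad T(\cF)=\sH^h(\cF).
\]
These functors turn exact triangles into long exact sequences. We omit restrictions to $U$ from the notation.

\begin{lemma}\label{lem:T}
In Setting \ref{setting} the following hold.
\begin{enumerate}
\item For every abelian sheaf $\cG$ on $X_0$, the map $\sH^a(\cG)\to H^a_z(\cG)$ is bijective for $a\ge h-m$.
\item $\sH^{h-1}(\Omega^{<b}_U)=0$ for $b\le m$.
\item $C_n\colon\sH^{h-b}(Z^b_n)\to\sH^{h-b}(\Omega^b_U)$ is zero for $0<b\le m$ and $n\gg0$.
\item $T(\cB)$ is $p$-torsion-free, and $T(\cO_U)\to T(\cB/\varpi)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
The cokernel of $\nu_!\nu^{-1}\cG\to\cG$ is supported on the singular locus, whose germ at $z$ has dimension at most $h-m-2$. Its local cohomology vanishes in degrees $\ge h-m-1$ by Grothendieck's vanishing theorem \cite[Tag 0A3G]{Stacks}. This proves (1).

For $i<m$, part (1) and Proposition \ref{prop:charp}(1) give $\sH^{h-1-i}(\Omega^i_U)=H^{h-1-i}_z(\Omega^{[i]}_{X_0})=0$, which proves (2). Likewise, (3) follows from Proposition \ref{prop:charp}(2).

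By (1) we have $T(\cB)=H^h_z(\cB)$. This group is $p$-torsion-free because $H^{h-1}_z(\cB/p)=0$ by Theorem \ref{thm:Bhatt}(1). Finally, the quotient of $R^+$ by a prime lying over $(\varpi)$ is an absolute integral closure of $R/\varpi$. Thus $R/\varpi\to(R/\varpi)^+$ factors through $R^+/\varpi$, and Proposition \ref{prop:charp}(3) applies.
\end{proof}

The following theorem is the main step towards Theorem \ref{thm:A}.

\begin{theorem}\label{thm:key}
In Setting \ref{setting}, let $b\le m$ and suppose that $g\in T(G^b)$ maps to zero in $T(\cB)$. Then $g$ maps to zero in $T(G^b/\varpi^l)$ for every $l\ge1$.
\end{theorem}
\begin{proof}
For $n\ge0$ put $e_n=\varphi^n(e)$. This is an Eisenstein polynomial, so $V_n=\fS/e_n$ is a discrete valuation ring with uniformiser $u$. Put
\[
K_n=\Delta/e_n,\qquad N_n=\ker\bigl(\rho\colon T(K_n)\to T(\bA/e_n)\bigr).
\]
The map $\varphi^n$ identifies $\cB=\bA/e$ with $\bA/e_n$. By Lemma \ref{lem:T}(4), $T(\bA/e_n)$ is therefore a torsion-free $V_n$-module, and so $N_n$ is saturated in $T(K_n)$.

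By \eqref{eq:kappa} we have $K_n/u=\Omega^\bullet_U$. Write $\bar\eta\in T(\Omega^\bullet_U)$ for the reduction of $\eta\in T(K_n)$, and set
\[
\overline N=\{\bar\eta:\eta\in N_n\text{ for some }n\ge0\}.
\]
This set is stable under multiplication by $k$. We shall prove the following for $0\le b\le m$:
\begin{equation}\tag{$\ast_b$}
\text{if $g\in T(\tau^{\le b}\Omega^\bullet_U)$ and $\iota(g)\in\overline N$, then $g=0$.}
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{Assume $(\ast_b)$. Let $n\ge0$ and $l\ge1$ satisfy $(e,u^l)=(e_n,u^l)$, so that $\HT/u^l=K_n/u^l$. If $\eta\in N_n$ and $g\in T(G^b/u^l)$ have the same image in $T(K_n/u^l)$, then $g=0$.}

We use induction on $l$; the hypothesis on ideals passes to smaller exponents. For $l=1$ the claim follows from $(\ast_b)$. For $l>1$, the reduction of $g$ modulo $u$ vanishes by $(\ast_b)$. Hence $g$ is the image of some $g'\in T(G^b/u^{l-1})$ under multiplication by $u$. The square
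\[
\begin{tikzcd}
K_n\ar[r,"u"]\ar[d]&K_n\ar[d]\\
K_n/u^{l-1}\ar[r,"u"]&K_n/u^l
\end{tikzcd}
\]
is homotopy cartesian. Its Mayer--Vietoris sequence provides $\eta'\in T(K_n)$ with $u\eta'=\eta$ whose image in $T(K_n/u^{l-1})$ is $\iota(g')$. Since $N_n$ is saturated, $\eta'\in N_n$. By induction $g'=0$, and so $g=0$.

Taking $n=0$ in Step 1, we see that $(\ast_b)$ implies the theorem.

\medskip\noindent\textbf{Step 2.} \emph{Assume $(\ast_a)$ for all $a<b$, and let $\eta\in N_n$. Then the image $\eta^{(1)}\in T(\cN^0/e_{n+1})$ of $\eta$ under the semilinear map $\Delta\to\Delta^{(1)}$ lifts to a class $\tilde\eta\in T(\cN^b/e_{n+1})$, and $\varphi_b(\tilde\eta)\in N_{n+1}$.}

Suppose that $a\le b$ and that $\tilde\eta\in T(\cN^a/e_{n+1})$ lifts $\eta^{(1)}$. By Lemma \ref{lem:Nygaard}(2) and the equivariance of $\rho$,
\[
e^a\rho(\varphi_a(\tilde\eta))=\rho(\varphi_0(\eta^{(1)}))=\varphi(\rho(\eta))=0.
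\]
As $e\ne0$ in $V_{n+1}$, it follows that $\varphi_a(\tilde\eta)\in N_{n+1}$.

It remains to lift $\tilde\eta$ one step further when $a<b$. The ring $\fS/(e,e_{n+1})$ is a quotient of both $V$ and $V_{n+1}$ and has finite length $l\ge1$. Hence
\[
(e,e_{n+1})=(e,u^l)=(e_{n+1},u^l),
\]
and $G^a/e_{n+1}=G^a/u^l$. By Lemma \ref{lem:Nygaard}(1), the classes $q_a(\tilde\eta)\in T(G^a/u^l)$ and $\varphi_a(\tilde\eta)\in N_{n+1}$ have the same image in $T(K_{n+1}/u^l)$. Step 1 gives $q_a(\tilde\eta)=0$, so $\tilde\eta$ lifts to $T(\cN^{a+1}/e_{n+1})$.

\medskip\noindent\textbf{Step 3.} \emph{Statement $(\ast_0)$ holds.}

Let $g\in T(G^0/\varpi)=T(\cO_U)$ and suppose that $\iota(g)=\bar\eta$ with $\eta\in N_n$. We have $\bA\otimes^L_\fS k=\cB/\varpi$, and the image of $g$ in $T(\cB/\varpi)$ is the reduction of $\rho(\eta)=0$. Thus $g=0$ by Lemma \ref{lem:T}(4).

\medskip\noindent\textbf{Step 4.} \emph{If $0<b\le m$ and $(\ast_a)$ holds for all $a<b$, then $(\ast_b)$ holds.}

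Let $\Sigma\subseteq\sH^{h-b}(Z^b)=T(Z^b[-b])$ be the set of classes whose image in $T(\Omega^\bullet_U)$ lies in $\overline N$. For $w\in\sH^{h-b}(Z^b)$, write $w^\circ\in\sH^{h-b}(\Omega^b_U)$ for its image under the inclusion $Z^b\subseteq\Omega^b_U$ of abelian sheaves. We make three observations.

(i) \emph{Every $g\in T(\tau^{\le b}\Omega^\bullet_U)$ with $\iota(g)\in\overline N$ is the image of an element of $\Sigma$.} Write $\iota(g)=\bar\eta$ and take $\tilde\eta$ as in Step 2. The class $\gamma_b(\tilde\eta)\in T(\Omega^{\ge b}_U)$ lifts $\bar\eta$, so $g$ maps to zero in $T(\Omega^{<b}_U)$. Now use the triangle $Z^b[-b]\to\tau^{\le b}\Omega^\bullet_U\to\Omega^{<b}_U$.

(ii) \emph{For every $w\in\Sigma$ there is $w'\in\Sigma$ with $C(w')=w^\circ$.} Let $\bar\eta$, with $\eta\in N_n$, be the image of $w$, and take $\tilde\eta$ as in Step 2. By Lemma \ref{lem:T}(2), the map $T(\Omega^{\ge b}_U)\to T(\Omega^\bullet_U)$ is injective. Hence $\gamma_b(\tilde\eta)$ is the image of $w$ in $T(\Omega^{\ge b}_U)$. Let $g'\in T(\tau^{\le b}\Omega^\bullet_U)$ be the reduction of $q_b(\tilde\eta)$. By Lemma \ref{lem:Nygaard}, we have
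\[
\iota(g')=\overline{\varphi_b(\tilde\eta)}\in\overline N,\qquad C(g')=\lambda^bw^\circ.
\]
By (i), $g'$ is the image of some $w''\in\Sigma$, and we take $w'=\lambda^{-pb}w''$.

(iii) \emph{We have $C(w)=0$ for every $w\in\Sigma$.} By (ii) there are $w=w_1,w_2,\ldots$ in $\Sigma$ with $C(w_{n+1})=w_n^\circ$. We construct classes $v_n\in\sH^{h-b}(Z^b_n)$ that map to $w_n$ under the inclusion $Z^b_n\subseteq Z^b$ and satisfy $C_n(v_n)=C(w)$. Start with $v_1=w$. By the definition of $Z^b_{n+1}$, the sequence of abelian sheaves
\[
0\to Z^b_{n+1}\xrightarrow{({\rm incl},\,C)}Z^b\oplus Z^b_n\xrightarrow{C-{\rm incl}}\Omega^b_U\to0
\]
is exact. The pair $(w_{n+1},v_n)$ maps to $C(w_{n+1})-w_n^\circ=0$, so it comes from a class $v_{n+1}$, which has the required properties. Lemma \ref{lem:T}(3) now gives $C(w)=C_n(v_n)=0$ for $n\gg0$.

To conclude, let $g$ be as in $(\ast_b)$. By (i) and (iii), $C(g)=0$. The triangle
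\[
\tau^{\le b-1}\Omega^\bullet_U\to\tau^{\le b}\Omega^\bullet_U\xrightarrow{C}\Omega^b_U[-b]
\]
shows that $g$ comes from a class in $T(\tau^{\le b-1}\Omega^\bullet_U)$. That class vanishes by $(\ast_{b-1})$.
\end{proof}

\subsection{Base change for reflexive differentials}
Let $\Omega^{[i]}_{X/V}$ be the reflexive hull of $\Omega^i_{X/V}$. The next result follows from a standard depth argument unless $i=m$ and the singular locus has codimension exactly $m+2$. In that case we use Theorem \ref{thm:key}.

\begin{proposition}\label{prop:basechange}
In Setting \ref{setting}, $\Omega^{[i]}_{X/V}/\varpi=\Omega^{[i]}_{X_0}$ for all $i\le m$.
\end{proposition}
\begin{proof}
Put $M=\Omega^{[i]}_{X/V}$. As $M$ satisfies $(S_2)$, the sheaf $M/\varpi$ is torsion-free on $X_0$. It embeds in $\Omega^{[i]}_{X_0}$ with a cokernel $Q$ supported on $\Sing(X_0)$. Suppose that $Q\ne0$. Let $z$ be a generic point of its support, of codimension $h\ge m+2$ in $X_0$. Then
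\[
Q_z=H^1_z(M/\varpi)=H^2_z(M)[\varpi],\qquad H^2_z(M)/\varpi H^2_z(M)\subseteq H^2_z(M/\varpi)=H^2_z(\Omega^{[i]}_{X_0}).
\]
Since $M$ is $(S_2)$ and $\dim\cO_{X,z}\ge3$, the module $H^2_z(M)$ has finite length by Grothendieck's finiteness theorem. If $h>i+2$, it vanishes by Proposition \ref{prop:charp}(1) and Nakayama's lemma, a contradiction.

Thus $i=m$ and $h=m+2$. The punctured spectrum $U_z$ of $\cO_{X_0,z}$ then lies in $U$, and $\sH^a(\cF)=H^{a-1}(U_z,\cF)$. Take $\omega\in(\Omega^{[m]}_{X_0})_z=H^0(U_z,\Omega^m_U)$. By Definition \ref{def:main}(2) and Lemma \ref{lem:Nygaard}(4), we can write $\omega=\pr(\omega')$ with
\[
\omega'\in H^m(U_z,\tau^{\le m}\Omega^\bullet_U)=\sH^{h-1}(G^m/\varpi).
\]
The Bockstein of $\omega'$ in $T(G^m)$ is killed by $\varpi$, so it maps to zero in $T(\cB)$. By Theorem \ref{thm:key}, it maps to zero in $T(G^m/\varpi^l)$ for every $l$. This means that $\omega'$ lifts to $\sH^{h-1}(G^m/\varpi^{l+1})$. Applying $\pr$, we see that $\omega$ lifts to $H^0(U_z,M/\varpi^{l+1})$. Hence the class of $\omega$ in $Q_z\subseteq H^2_z(M)$ lies in $\varpi^lH^2_z(M)$ for all $l$, and so it is zero. This shows that $Q_z=0$, again a contradiction.
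\end{proof}

\section{$m$-$F$-rational fibres and $m$-rational singularities}

\subsection{One $m$-$F$-rational fibre suffices}
We now transfer Theorem \ref{thm:key} to the generic fibre. In Setting \ref{setting}, choose a log resolution of $X_K$ that is the blow-up of an ideal cosupported on $\Sing(X_K)$. Blowing up the contraction of this ideal to $R$ extends the resolution to a projective birational morphism $\pi\colon Y\to X$. It is an isomorphism over the smooth locus $X^{\rm sm}$ of $X$ over $V$. We have no control over the special fibre of $Y$, and we shall need none.

\begin{proposition}\label{prop:generic}
In Setting \ref{setting}, consider a section of $X\to\Spec V$ with closed point $x$ and generic point $y$. Let $i\le m$, and assume that $\pi_*\Omega^i_{Y_K}=\Omega^{[i]}_{X_K}$. Then
\[
H^j_y(\Omega^{[i]}_{X_K})\to H^j_y(R\pi_*\Omega^i_{Y_K})
\]
is injective for $j\le d-i$.
\end{proposition}
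\begin{proof}
Let $\p\subseteq R$ be the ideal of the section, and put $M=\Omega^{[i]}_{X/V}$ and $H=H^{d-i}_\p(M)$. We use the functors $\sH^a$ and $T$ for $z=x$, so that $h=d$.

\medskip\noindent\textbf{Step 1.} By Propositions \ref{prop:basechange} and \ref{prop:charp}(1), $M/\varpi$ has depth at least $d-i$ at $x$. So $M$ has depth at least $d-i+1$ at $x$, and at least $d-i$ at $y$. This settles the case $j<d-i$ and shows that $H^j_\p(M)=0$ for $j<d-i$. The module $H$ is $\varpi$-torsion-free because $H^{d-i-1}_x(M/\varpi)=0$, and $H[1/p]=H^{d-i}_y(\Omega^{[i]}_{X_K})$. Moreover, $H$ is the union of the submodules
\[
H[\p^n]=\Ext^{d-i}_R(R/\p^n,M),
\]
which are saturated and finite over $V$. Therefore
\begin{equation}\label{eq:separated}
\bigcap_{l}\varpi^lH=0.
\end{equation}

\medskip\noindent\textbf{Step 2.} Put $P=R\pi_*L\Omega^i_{Y/V}$ and $P'=R\pi_*\Omega^i_{Y/V}$. The completions of $M$, $P$, and $P'$ are complexes on $X_0$, and each restricts to $\Omega^i_\fU$ on $U$. Hence there are natural maps
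\[
H^{d-i}_x(\widehat M)=\sH^{d-i}(\Omega^i_\fU)\xrightarrow{\ f\ }H^{d-i}_x(\widehat P)\xrightarrow{\ f'\ }H^{d-i}_x(\widehat{P'}),
\]
where the equality is Lemma \ref{lem:T}(1). Since $Y_K$ is smooth, the cohomology sheaves of the cone of $P\to P'$ are coherent and $p$-power torsion. Only finitely many of them contribute to a given local cohomology group. Thus the kernel of $f'$ is killed by a power of $p$.

On affine open subsets $\Spec S\subseteq Y$ we have the functorial maps
\[
\widehat{L\Omega^i_{S/V}}[-i]\to\HT_S\to\widehat{S^+}
\]
of Subsections \ref{ss:prism} and \ref{ss:plus}. Pushing them forward and using Theorem \ref{thm:Bhatt}(2) gives a map $\widehat P[-i]\to\cB$. On $U$ it is the composition of $\alpha_i$ with $G^i\to\HT\to\cB$. Consequently, the composition
\begin{equation}\label{eq:toB}
\sH^{d-i}(\Omega^i_\fU)\xrightarrow{\alpha_i}T(G^i)\to T(\cB)=H^d_x(\cB)
\end{equation}
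factors through $f$.

\medskip\noindent\textbf{Step 3.} Restriction to $X^{\rm sm}$ gives a map $\pi_*\Omega^i_{Y/V}\to M$, which by assumption is an isomorphism after inverting $p$. So for some $r$ there is a map
\[
\beta\colon M\to\pi_*\Omega^i_{Y/V}\to P'
\]
that restricts to multiplication by $p^r$ on $X^{\rm sm}$. It induces the map $p^rf'f$ on $H^{d-i}_x(\widehat M)$.

Suppose that $\xi\in H$ maps to zero in $H^{d-i}_y(R\pi_*\Omega^i_{Y_K})=H^{d-i}_\p(P')[1/p]$. Then $\beta(\xi)\in H^{d-i}_\p(P')$ is $p$-power torsion. Let $\hat\xi\in H^{d-i}_x(\widehat M)$ be the image of $\xi$ under the map induced by $M\to\widehat M$; here we use that $V(\p)\cap X_0=\{x\}$. By naturality $f'f(\hat\xi)$ is $p$-power torsion, and hence so is $f(\hat\xi)$. As $T(\cB)$ is torsion-free, \eqref{eq:toB} sends $\hat\xi$ to zero.

By Theorem \ref{thm:key}, $\alpha_i(\hat\xi)$ vanishes in $T(G^i/\varpi^l)$ for all $l$. Applying $\pr$ and Lemma \ref{lem:split}, we find that $a_i\xi$ vanishes in
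\[
\sH^{d-i}(\Omega^i_\fU/\varpi^l)=H^{d-i}_x(M/\varpi^l)=H^{d-i}_\p(M/\varpi^l).
\]
Thus $a_i\xi\in\varpi^lH$ for all $l$. By \eqref{eq:separated} and torsion-freeness, $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The fibre $X_s$ is Cohen--Macaulay and geometrically normal. After shrinking $\cX$ around $X_s$, all fibres are geometrically normal of pure dimension $d$ \cite[\S12.1]{EGA}. If $d\le1$, they are smooth and we are done. Otherwise, Remark \ref{rem:top} lets us assume that $m\le d-2$, and then $\codim\Sing(X_s)\ge m+2$. We run the argument below first for $m=0$. For $m>0$ we may therefore shrink $\cX$ further and assume that $X_K$ has rational singularities.

Let $\Gamma\subseteq X_K$ be the closed subset where $X_K$ is not pre-$m$-rational. We must show that its closure in $\cX$ does not meet $X_s$. If it does, there are a discrete valuation ring $V$ and a morphism $\Spec V\to\cX$ sending the generic point into $\Gamma$ and the closed point into $X_s$ \cite[Tag 054F]{Stacks}. Enlarging $V$, we may assume that it is complete with algebraically closed residue field.

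The scheme $\cX\times_A\Spec V$ is normal, and its special fibre is pre-$m$-$F$-rational. It has a section at whose generic point $y$ the generic fibre is not pre-$m$-rational. A small affine neighbourhood $X$ of this section is as in Setting \ref{setting}. The assumption of Proposition \ref{prop:generic} holds for all $i\le m$: for $i=0$ by normality, and for $i>0$ by Theorem \ref{thm:char0}(1). Hence the maps in Theorem \ref{thm:char0}(3), with $P^i$ the direct image of the forms without poles, are injective at $y$. By Subsection \ref{ss:notation} they are injective in a neighbourhood of $y$. The generic fibre is therefore pre-$m$-rational near $y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Since $2m+2\ge m+2$, Theorem \ref{thm:B} applies near each connected component of $X_s$. The relative dimension is locally constant near $X_s$, and the fibre dimension of the non-smooth locus is upper semicontinuous. So the singular locus of the generic fibre has codimension greater than $2m+1$ near $X_s$. This proves the first assertion. If $\cX$ is proper, the complement of the neighbourhood has closed image in $\Spec A$. This image omits $s$, and hence omits the generic point.
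\end{proof}

\begin{example}\label{ex:sharp}
For any prime $p$, let
\[
\cX=\Spec\bZ_{(p)}[x,y,z,w]/\bigl(xy-z(z-pw)\bigr).
\]
The special fibre is the product of the surface $xy=z^2$ and a line. It is a simplicial toric threefold, singular in codimension two, and so it is pre-$m$-$F$-rational for all $m$ by \cite[Example 3.8]{KW26}. The generic fibre is the cone over a smooth quadric surface. This toric variety is not simplicial, so it is not pre-$1$-rational at its vertex \cite[Proposition E]{SVV}. The vertex specialises to the origin of the special fibre. Thus Theorem \ref{thm:B} fails in codimension two for every $m\ge1$.
\end{example}

\subsection{Pre-$m$-rationality and large primes}
In this subsection we prove Theorem \ref{thm:C}. The proofs in \cite{KW26} rely on the vanishing of $R^{>0}\pi_*\Omega^i_Y(\log E)$, which can fail when the singular locus has small codimension. We replace it by the corresponding properties of a hyperresolution.

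We may assume that $X$ is affine of dimension $d$. We may also enlarge $A$ and $K$, since pre-$m$-$F$-rationality is insensitive to finite extensions of the ground field. A closed point $s$ is called \emph{general} if it lies in a sufficiently small dense open subset of $\Spec A$. Given finitely many objects and maps of $D^b_{\rm coh}(X)$, the following properties hold on $X$ if and only if they hold on $X_s$ for one, equivalently every, general $s$:
\begin{itemize}
\item vanishing or reflexivity of a cohomology sheaf,
\item being an isomorphism,
\item vanishing of $H^j_x$, or injectivity on $H^j_x$, at all closed points $x$.
\end{itemize}
This follows from generic freeness and duality; see \cite[Proposition 2.11 and Corollary 2.13]{KW26}.

The case $m=0$ of Theorem \ref{thm:C} is the result of \cite{Smi97,Har98,MS97}. We may thus assume that $m\ge1$, that $X$ has rational singularities, and that $X_s$ is $F$-rational for general $s$.

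Fix a projective log resolution $\pi\colon Y\to X$ whose exceptional divisor $E$ supports an effective $\bQ$-divisor $D$ with $\lfloor D\rfloor=0$ and $-D$ relatively ample. Fix a finite semisimplicial hyperresolution $\epsilon\colon X_\bullet\to X$ whose terms have dimension at most $d$ and whose zeroth term has $Y$ as a component \cite{GNPP}. We spread these out and keep the same letters for their reductions. For any of the functorial sheaves $\cG$ of Subsection \ref{ss:Cartier}, or a quotient of two of them, put
\[
\underline\cG=R\epsilon_*\cG_{X_\bullet}\in D^{\ge0}_{\rm coh}(X_s).
\]
There is a natural map $\underline\cG\to R\pi_*\cG_Y$, and functorial exact sequences give exact triangles. For general $s$, the complex $\DB^i$ is the reduction of $\DB^i_X$.

\begin{lemma}\label{lem:hyper}
Suppose that $X$ is pre-$(m-1)$-rational and that $s$ is general. Then for all $n\ge1$:
\begin{enumerate}
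\item $\cH^0(\underline Z^i_n)=Z_n\Omega^{[i]}_{X_s}$ and $\underline B^i_n=B_n\Omega^{[i]}_{X_s}$ for $i\le m$,
\item $C_n\colon Z_n\Omega^{[i]}_{X_s}\to\Omega^{[i]}_{X_s}$ is surjective for $i\le m$,
\item $B_n\Omega^{[m]}_{X_s}\to R\pi_*B^m_{n,Y}$ is split injective.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{thm:char0}, we may assume that $\cH^0(\DB^i)=\Omega^{[i]}_{X_s}$ for all $i$. We may also assume that for $i<m$ the complex $\DB^i$ is a sheaf and maps isomorphically to $\bD\DB^{d-i}$. These are the only conditions imposed on $s$.

The sheaf $Z^i_n$ is the kernel of $dC_{n-1}$ on $F_*Z^i_{n-1}$, where $Z_0^i=\Omega^i$, and $B^i_n$ is the kernel of $C_n$. By left exactness, $\cH^0(\underline Z^i_n)$ and $\cH^0(\underline B^i_n)$ are therefore the corresponding reflexive sheaves. We have $\underline B^0=0$. If $i<m$ and $\underline B^i$ is a sheaf, then $\underline Z^i$ is a sheaf by \eqref{eq:BZO}. By \eqref{eq:ZOB}, the complex $\underline B^{i+1}$ then lies in $D^{\le0}$, so it is a sheaf as well. By induction and \eqref{eq:BBB}, $\underline B^i_n$ is a sheaf for $i\le m$. This proves (1), and (2) follows from $\cH^1(\underline B^i_n)=0$.

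For (3) we use the perfect pairing $C_n(\alpha\wedge\beta)$ between $F^n_*\Omega^i_Y$ and $F^n_*\Omega^{d-i}_Y$, with values in $\omega_Y$ (see \cite{Mil76} and compare \cite[Lemma 4.6]{KW26}). It identifies the duals of $\Omega^i$, $Z^i$, and $B^i_n$ on $Y$ with
\[
\Omega^{d-i},\qquad F_*\Omega^{d-i}/B^{d-i},\qquad Q^{d-i}_n:=F^n_*\Omega^{d-i}/Z^{d-i}_n,
\]
respectively; note that $Q_1^{d-i}=B^{d-i+1}$. Up to sign, the duals of \eqref{eq:BZO} for $n=1$, of \eqref{eq:ZOB}, and of \eqref{eq:BBB} are
\begin{gather*}
0\to\Omega^{d-i}\xrightarrow{C^{-1}}F_*\Omega^{d-i}/B^{d-i}\xrightarrow{d}B^{d-i+1}\to0,\\
0\to B^{d-i}\to F_*\Omega^{d-i}\to F_*\Omega^{d-i}/B^{d-i}\to0,\\
0\to B^{d-i+1}\to Q^{d-i}_n\to F_*Q^{d-i}_{n-1}\to0.
\end{gather*}
These three sequences are defined, exact, and functorial on every term of $X_\bullet$. For each sheaf $\cG$ above, with dual partner $\cG'$, Grothendieck duality gives a map
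\[
\psi_\cG\colon\underline\cG\to R\pi_*\cG_Y\cong\bD R\pi_*\cG'_Y\to\bD\underline{\cG'}.
\]
The maps $\psi_\cG$ are compatible with $F_*$ and with the three exact triangles. The map $\psi_{B^0}$ is an isomorphism, because $B^0$ and $B^{d+1}$ vanish on all terms of $X_\bullet$. The map $\psi_{\Omega^i}$ is an isomorphism for $i<m$. By induction, $\psi_{Z^i}$ and $\psi_{B^{i+1}}$ are isomorphisms for $i<m$, and hence so is $\psi_{B^m_n}$. Since $\psi_{B^m_n}$ factors through $R\pi_*B^m_{n,Y}$, this proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The implication (2)$\Rightarrow$(3) is clear.

\medskip\noindent(3)$\Rightarrow$(1). By induction on $m$, we may assume that $X$ is pre-$(m-1)$-rational. Choose a general $s$ such that $X_s$ is pre-$m$-$F$-rational. As in the proof of \cite[Theorem 4.1]{KW26}, we compare connecting homomorphisms. By Lemma \ref{lem:hyper}, the sequence
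\[
0\to B_n\Omega^{[m]}_{X_s}\to Z_n\Omega^{[m]}_{X_s}\to\Omega^{[m]}_{X_s}\to0
\]
is exact and maps to the derived direct image of \eqref{eq:BZO} on $Y$. For every closed point $x$ we get a commutative square
\[
\begin{tikzcd}
H^j_x(\Omega^{[m]}_{X_s})\ar[r]\ar[d]&H^{j+1}_x(B_n\Omega^{[m]}_{X_s})\ar[d]\\
H^j_x(R\pi_*\Omega^m_Y)\ar[r]&H^{j+1}_x(R\pi_*B^m_{n,Y}).
\end{tikzcd}
\]
For $j\le d-m$ and $n\gg0$, the top map is injective by Definition \ref{def:main}(3). The right map is injective by Lemma \ref{lem:hyper}(3). So the left map is injective. As $s$ is general, the same holds in characteristic zero, and $X$ is pre-$m$-rational by Theorem \ref{thm:char0}(3).

\medskip\noindent(1)$\Rightarrow$(2). Conditions (1) and (2) of Definition \ref{def:main} hold for general $s$, the latter by Lemma \ref{lem:hyper}(2). We verify condition (3) by Hara's method \cite{Har98}, as adapted in \cite[Theorem 4.4]{KW26}. Let $p$ be the characteristic of $k(s)$. Fix a closed point $x\in X_s$ and put
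\[
h^j(-)=H^j_x(R\pi_*(-)),\qquad \cF^i=\Omega^i_Y(\log E),\qquad \cF^i_p=\cF^i(\lfloor pD\rfloor).
\]
For general $s$ and all $x$ we have:
\begin{itemize}
\item[(a)] $H^j_x(\Omega^{[i]}_{X_s})\to h^j(\cF^i)$ is injective for $i\le m$ and $i+j\le d$,
\item[(b)] $h^j(\cF^i)=0$ for $i+j<d$,
\item[(c)] $h^j(\cF^i_p)=0$ for $j<d$.
\end{itemize}
Indeed, (a) is the reduction of Theorem \ref{thm:char0}(3). Statement (b) is dual to the reduction of Steenbrink's vanishing $R^q\pi_*\Omega^a_Y(\log E)(-E)=0$ for $a+q>d$ \cite{Ste85}. Statement (c) is dual to the vanishing of $R^{>0}\pi_*\cF^{d-i}(-E-\lfloor pD\rfloor)$. By Serre vanishing, this holds on the model over $A$ with any large integer in place of $p$, and it passes to the fibres by flatness.

Let $Z^i_D$ and $B^i_D$ be the cycles and boundaries of the complex $F_*\cF^\bullet_p$. Since $\lfloor D\rfloor=0$, \cite[Lemma 3.3]{Har98} gives exact sequences
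\[
0\to Z^i_D\to F_*\cF^i_p\to B^{i+1}_D\to0,\qquad 0\to B^i_D\to Z^i_D\xrightarrow{C}\cF^i\to0.
\]
Suppose that $i+j\le d$ and $j<d$. By (c), the map $h^{j-1}(B^{i+1}_D)\to h^j(Z^i_D)$ is surjective. By (b), we have $h^{j-2}(\cF^{i+1})=0$, so the map $h^{j-1}(B^{i+1}_D)\to h^{j-1}(Z^{i+1}_D)$ is injective. Induction on $j$, starting from $j<0$, shows that $h^j(Z^i_D)=0$.

By Lemma \ref{lem:hyper}(1), sections of $Z\Omega^{[i]}_{X_s}$ extend to closed forms on $Y$ for $i\le m$. Hence for $0<i\le m$ and $i+j\le d$, the composition
\[
H^j_x(Z\Omega^{[i]}_{X_s})\xrightarrow{C}H^j_x(\Omega^{[i]}_{X_s})\to h^j(\cF^i)
\]
factors through $h^j(Z^i_D)=0$. By (a), the first map is zero. Every $C_n$ with $n\ge1$ factors through this map, so $X_s$ is pre-$m$-$F$-rational.
\end{proof}

\end{document}
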